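\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ag}{\mathsf{A}_g}
\newcommand{\hg}{\mathsf{H}_g}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Totally geodesic subvarieties and hyperelliptic families]{A lower bound for
totally geodesic subvarieties containing a family of hyperelliptic Jacobians}
\author{Claude}
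\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a totally geodesic subvariety of $\ag$ containing infinitely many
hyperelliptic Jacobians has dimension at least $g^{1/4}/8-1$. Thus, for every
non-isotrivial family of hyperelliptic curves, the smallest special subvariety containing
it and its monodromy group have dimension bounded below by a power of the genus. The
Coleman--Oort conjecture only excludes that the family fills up a special subvariety.
A similar bound holds for abelian covers of the line, in terms of the number of branch
points. We also show that an abelian variety not defined over $\Qb$ has multiplicity
$O(\sqrt g)$ in hyperelliptic Jacobians of genus $g$. The proofs are local on the base.
They compare degrees of sheaves of differential operators acting on abelian integrals,
viewed as functions of both the point and the parameter.
\end{abstract}

\maketitle

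\tableofcontents

\section{Introduction}\label{se1}

Let $\ag$, $g\geq 2$, be the moduli space of principally polarized complex abelian
varieties, and let $\hg\subset\ag$ be the locus of Jacobians of smooth hyperelliptic
curves. An algebraic subvariety of $\ag$ is \emph{totally geodesic} if it is the image of
a complete complex submanifold of the Siegel space which is totally geodesic for the Siegel
metric. These are the weakly special subvarieties \cite[Theorem 4.3]{Mo1}. They include
all special (Shimura) subvarieties.

One expects the locus of Jacobians to be strongly curved in $\ag$. Its second fundamental
form is multiplication by a canonical meromorphic $2$--form on the square of the curve
\cite{CFG}. Biswas, Colombo, Frediani and Pirola showed that the projective structure
defined by this $2$--form recovers the Siegel form \cite{BCFP}. The second fundamental form
gives upper bounds for the dimension of totally geodesic subvarieties inside the Jacobian
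locus \cite{CFG}, \cite{FP}. The best known form of the expectation is the Coleman--Oort
conjecture: for large $g$, no special subvariety of positive dimension is generically
contained in the Jacobian locus. For $\hg$ and $g\geq 8$ this is due to Lu--Zuo and Moonen
\cite{LZ}, \cite{Mo3}; for cyclic covers of the line see \cite{Mo2}, \cite{CLZ}. A proof
for all curves of genus $g\geq 1000$ appears in a recent preprint of J.~Chen \cite{Ch}.

These results are about subvarieties \emph{contained} in the Jacobian locus. The point of
view of unlikely intersections (see \cite{BKU}) leads to a stronger question. How small can
a totally geodesic subvariety be if it merely \emph{contains} a curve of Jacobians? For
special subvarieties the theorems above exclude dimension one. They do not exclude that
there is, in every genus, a curve of hyperelliptic Jacobians lying on a Shimura surface.
To our knowledge no lower bound tending to infinity was known. Our first main result gives
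one (see Theorem \ref{thm-hyp}).

\begin{teo}\label{th1}
Let $Y\subset\ag$ be a totally geodesic subvariety such that $Y\cap\hg$ is infinite. Then
$$\dim Y\,\geq\,\tfrac18\, g^{1/4}-1\,.$$
\end{teo}

There are examples with $\dim Y=\lfloor (g+1)/2\rfloor$ (Remark \ref{rem-ex}), so the
least possible dimension lies between two powers of $g$. The theorem has the following
consequences (Corollary \ref{cor}).
\begin{enumerate}
\item The algebraic monodromy group of every non-isotrivial family of hyperelliptic curves
of genus $g$ has dimension at least $g^{1/4}/4-2$.
\item A hyperelliptic curve whose Jacobian lies on a special subvariety of dimension
$d<g^{1/4}/8-1$ is defined over $\Qb$. This applies, for instance, to Jacobians isogenous
to a product $E_1^{m_1}\times\cdots\times E_d^{m_d}$ of powers of elliptic curves, as in
the problem of Ekedahl and Serre \cite{ES}.
\end{enumerate}

Here is the idea of the proof. The arguments of \cite{LZ} and \cite{Ch} use that the
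period map uniformizes the base of the family. This is not available for an arbitrary curve
in $Y$. We keep only a local consequence of the hypothesis: over a disc with coordinate $t$
there is a frame of holomorphic differentials all of whose periods lie in one vector space
of functions, of dimension $n\leq\dim Y+1$.

We regard the abelian integrals as functions of $t$ and of the coordinate $x$ on the line.
A differential operator in $x$ and $t$ which kills the periods turns them into algebraic
functions. This is the construction of Manin \cite{Ma}, and we apply it with operators of
all orders. Where the operator is regular, the result is a section of $\OO_{\PP^1}(-g-1)$.
This gives an inequality between degrees of sheaves of symbols, a two-variable analogue of
the Fuchs relation. If $g$ is large compared with $n$, the inequality forces the integrals
to satisfy partial differential equations with a characteristic vector field which has few
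poles and is tangent to substantially more than half of the moving branch points. We then
apply the inequality a second time, to operators of bounded order transversally to that
vector field, and find that no such vector field exists.

The method also applies to abelian covers of the line of any degree (see Theorem
\ref{thm-ab}).

\begin{teo}\label{th2}
Consider a non-isotrivial family of abelian covers of $\PP^1$ with $N$ branch points.
A totally geodesic subvariety containing their Jacobians has dimension at least
$N^{1/4}/36-1$.
\end{teo}

Finally, it bounds the multiplicity of a single isogeny factor, with no assumption on the
rest of the Jacobian (see Theorem \ref{thm-mult}). The trivial bound here is $m\leq g/a$.

\begin{teo}\label{th3}
Let $X$ be a complex abelian variety of dimension $a$ which cannot be defined over $\Qb$.
If $X^m$ is an isogeny factor of the Jacobian of a hyperelliptic curve of genus $g$, then
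$m\leq 130\,a^2\sqrt{2g+2}$.
\end{teo}

We do not obtain these statements for arbitrary curves; Remark \ref{rem-lim} says where the
hypothesis is used. The constants are not optimized, and Theorem \ref{th1} does not recover
the threshold $g\geq 8$ of \cite{LZ}, \cite{Mo3}.

Section \ref{se2} collects elementary facts on differentials on covers of the line and on
totally geodesic submanifolds. In Section \ref{se3} we introduce the sheaves of operators
and prove the degree inequality. Section \ref{se4} treats vector fields tangent to many
branch points. Section \ref{se5} contains the main estimate, Theorem \ref{main}, and in
Section \ref{se6} we deduce the three theorems from it.

\section{Differentials on abelian covers of the line}\label{se2}

\subsection{Twisted forms}\label{se2.1}

The forms below are the integrands of the Lauricella hypergeometric functions; see
\cite{DM}. Let $U$ be a disc with coordinate $t$, and let $e_1,\dots,e_N:U\to\C$ be
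holomorphic functions with pairwise distinct values. The curves $x=e_i(t)$ in $\PP^1\times
U$ are the \emph{branch curves}. The configuration is \emph{rigid} if all cross-ratios of
the $e_i$ are constant. Fix rational numbers $0<\alpha_i<1$ such that
\begin{equation}\label{eA}
A\,:=\,\alpha_1+\dots+\alpha_N\ \text{ is an integer, and }\ A\geq N/2\,.
\end{equation}
Put $y=\prod(x-e_i)^{\alpha_i}$ and $\Pi=\prod(x-e_i)$. A \emph{twisted form} is an
expression
\begin{equation}\label{etw}
\omega\,=\,y\,\frac{a(x,t)}{\Pi}\,dx\,,
\end{equation}
where $a$ is a polynomial in $x$ of degree at most $N-A-2$ with coefficients holomorphic
in $t$. We use the same term for a fixed value of $t$. The bound on the degree says that
$\omega$ is holomorphic at $x=\infty$. For fixed $t$ these forms make up a space of
dimension $N-A-1$.

Let $\gamma$ be a path from $e_i$ to $e_j$, possibly with $i=j$, which otherwise avoids
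the branch points. Choose a determination of $y$ along it. Transporting $\gamma$ over $U$
gives a holomorphic function $\pi_\gamma(t)=\int_\gamma\omega$, called a \emph{period} of
$\omega$. Given a local determination of $y$, a \emph{primitive} of $\omega$ is a function
$F(x,t)=\int_{e_i}^x\omega$, for any $i$ and any path. We shall use three properties.
\begin{itemize}
\item Two primitives differ by a period.
\item Primitives are holomorphic off the branch curves, including along $x=\infty$.
\item Near $x=e_j$, the primitive $F_j$ given by a short path from $e_j$ is $y$ times a
holomorphic function.
\end{itemize}

\begin{lemma}\label{lem-zero}
Fix $t$ and $i$. A twisted form whose periods along all paths starting at $e_i$ vanish is
zero.
\end{lemma}

\begin{proof}
The primitive $F$ based at $e_i$ does not depend on the path, and it equals $F_j$ near
each $e_j$. So $F/y$ is an entire function of $x$ vanishing at infinity.
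\end{proof}

\begin{defin}
A twisted form is \emph{stationary} if, for general $t$, the derivatives $\pi'_\gamma(t)$
of its periods are the periods of a twisted form on the fiber over $t$.
\end{defin}

A combination of stationary forms with coefficients holomorphic in $t$ is stationary. The
next lemma is the infinitesimal Torelli theorem in this setting.

\begin{lemma}\label{lem-tor}
Assume that $N-A\geq 2$. If all twisted forms are stationary, the configuration is rigid.
\end{lemma}

\begin{proof}
Let $\omega$ in \eqref{etw} be stationary, and fix a general $t$. Let $F$ be a primitive
of $\omega$. Let $\widetilde F$ be the primitive, along the same path, of the form with
periods $\pi'_\gamma(t)$. Then $r=(\partial_tF-\widetilde F)/y$ is independent of the path.
Taking $F=F_i$ shows that $r+e_i'a/\Pi$ is holomorphic at $e_i$. Also $r=O(x^{-A})$ at
infinity. Hence $r=-b/\Pi$ for a polynomial $b$ with
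$$\deg b\leq N-A\,,\qquad b(e_i)=e_i'\,a(e_i)\ \text{ for all }i\,.$$
Let $v$ be the polynomial obtained for $a=1$, and $b$ the one obtained for $a=x^{N-A-2}$.
The polynomial $b-x^{N-A-2}v$ vanishes at the $N$ points $e_i$, and by \eqref{eA} its
degree is less than $N$. So it is zero, and $\deg v\leq 2$. The equations $e_i'=v(e_i)$ say
that the velocity of the configuration is that of a global vector field on $\PP^1$.
Therefore the cross-ratios have zero derivative.
\end{proof}

\subsection{Eigenforms}\label{se2.2}

Let $C_t\to\PP^1$, $t\in U$, be a family of connected Galois covers with finite abelian
group $\Gamma$, unramified over $\infty$. Let $\chi$ be a nontrivial character of
$\Gamma$. Write its value on the local monodromy at the $i$-th branch point as
$\exp(2\pi\sqrt{-1}\,\alpha_i)$ with $0\leq\alpha_i<1$, and discard the points with
$\alpha_i=0$. Passing to $\overline\chi$ replaces each remaining $\alpha_i$ by
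$1-\alpha_i$, so one of $\chi,\overline\chi$ satisfies \eqref{eA}. For that character, the
twisted forms are the holomorphic $1$--forms on $C_t$ in the corresponding eigenspace. For
hyperelliptic curves of genus $g$ we have
\begin{equation}\label{ehyp}
N=2g+2\,,\qquad \alpha_i=1/2\,,\qquad A=g+1\,,
\end{equation}
and every holomorphic $1$--form is a twisted form.

The periods $\pi_\gamma$ span the same space of functions as the integrals of $\omega$ over
closed cycles of $C_t$. Indeed, a closed cycle can be based at a point over $e_1$.
Conversely, the commutator of the loops around the two ends of $\gamma$ (the Pochhammer
contour) lifts to a closed cycle, and the integral over it is a nonzero constant times
$\pi_\gamma$. In particular, the Gauss--Manin derivative of a stationary form lies in
$H^{1,0}(C_t)$.

\subsection{Totally geodesic submanifolds}\label{se2.3}

Let $C_t$, $t\in U$, be any family of curves of genus $g$, and identify all the spaces
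$H^1(C_t,\C)$. Then $H^{1,0}(C_t)$ is the graph of a linear map
$$Z(t)\,:\,H^{1,0}(C_0)\,\longrightarrow\,H^{0,1}(C_0)$$
which depends holomorphically on $t$. In these coordinates, which are also the starting
point of \cite{Ch}, the Siegel space is the domain of symmetric maps $Z$ with $\|Z\|<1$.

\begin{lemma}\label{lem-tg}
Assume that the period map takes values in a complete totally geodesic complex submanifold
$\widetilde Y$ of dimension $d$. Then there is a space of holomorphic functions on $U$, of
dimension at most $d+1$, which contains the integrals over all closed cycles of all the
forms $u+Z(t)u$, $u\in H^{1,0}(C_0)$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the tangent space of $\widetilde Y$ at $Z(0)=0$. The rotations
$Z\mapsto\zeta Z$, $|\zeta|=1$, are isometries which fix $0$ and preserve $\Theta$. So they
preserve $\widetilde Y=\exp_0\Theta$. Take $Z\in\widetilde Y$. The set of $\zeta$ with
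$\zeta Z\in\widetilde Y$ is a closed analytic subset of the disc $|\zeta|<1/\|Z\|$, and it
contains the unit circle. Hence it is the whole disc. Differentiating at $\zeta=0$ gives
$Z\in\Theta$. The required space is spanned by $1$ and the $d$ coordinates of
$Z(t)\in\Theta$.
\end{proof}

\section{Operators that kill the periods}\label{se3}

In Sections \ref{se3}--\ref{se5} we keep the notation of Section \ref{se2.1}. We fix
twisted forms $\omega_1,\dots,\omega_m$ and make the following assumptions.
\begin{enumerate}
\item[(H1)] The forms are linearly independent for general $t$.
\item[(H2)] All their periods lie in a complex vector space $\cP$ of holomorphic functions
on $U$, of finite dimension $n$.
\item[(H3)] At least one of them is not stationary.
\end{enumerate}

\subsection{The pairing}\label{se3.1}

Let $\Bbbk$ be the field of meromorphic functions on $U$. Then $K=\Bbbk(x)$ is the field
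of meromorphic functions on $\PP^1\times U$. Let $\cD=K[\partial_x,\partial_t]$ be the ring
of differential operators. For a left $K$--subspace $E\subset\cD$, let $E_j$ be the
subspace of operators of order at most $j$. Let $\sigma_j(E)$ be the space of their symbols
of order $j$. It lies in the space $S^j$ of forms of degree $j$ in $K[\xi,\tau]$, where
$\xi$ and $\tau$ are the symbols of $\partial_x$ and $\partial_t$.

Let $I\subset\cD$ be the left ideal of operators which kill $\cP$. Let
$$P(\partial_t)\,=\,\partial_t^n+p_{n-1}\partial_t^{n-1}+\dots+p_0\,,\qquad p_b\in\Bbbk\,,$$
be the ordinary differential operator with solution space $\cP$. A vector field
$D=\partial_t+v\partial_x$, $v\in K$, acts as $\partial_t$ on functions of $t$. Hence
$P(D)\in I$. Also $\partial_x\in I$.

Modulo $\cD\partial_x$, every operator is a polynomial in $\partial_t$ with coefficients in
$K$. A nonzero such polynomial of degree less than $n$ does not kill $\cP$, because the
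Wronskian of $\cP$ is nonzero. Therefore
\begin{equation}\label{esymI}
\sigma_j(I)=\xi S^{j-1}\ \text{ for }j<n\,,\qquad \sigma_j(I)=S^j\ \text{ for }j\geq n\,.
\end{equation}

For $L\in I$ and a primitive $F$ of $\omega_k$, put
$$\langle L,\omega_k\rangle\,:=\,y^{-1}L(F)\,.$$
By (H2) this depends neither on the primitive nor on the determination of $y$. It is
meromorphic on $\PP^1\times U$, as one sees along $x=e_j$ by taking $F=F_j$. We thus obtain
a $K$--linear map
\begin{equation}\label{eev}
\mathrm{ev}\,:\,I\,\longrightarrow\,K^m\,,\qquad
L\,\longmapsto\,(\langle L,\omega_k\rangle)_{1\leq k\leq m}\,.
\end{equation}
Its kernel $J$ is a left ideal of $\cD$. The determinant of the vectors
$\mathrm{ev}(\partial_x^b)$, $1\leq b\leq m$, is $y^{-m}$ times the Wronskian of the
functions $\omega_k/dx$, and it is nonzero by (H1). Hence
\begin{equation}\label{edim}
\dim_K I/J\,=\,m\,.
\end{equation}

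\subsection{Regular operators}\label{se3.2}

From now on all sheaves, points and degrees are taken on the curve $\PP^1_\Bbbk$. The
$e_i$ are rational points of this curve; put $B=e_1+\dots+e_N$. Let
$$T\,=\,\OO\,\partial_t\oplus T_{\PP^1}\,\cong\,\OO\oplus\OO(2)$$
be the bundle of vector fields. The bundle $S^jT$ has generic fiber $S^j$. It is globally
generated, of degree $j(j+1)$.

For a closed point $p$, let $\cD_p\subset\cD$ be the subring generated by $\OO_p$ and
$T_p$.

\begin{defin}
An operator $L$ is \emph{regular} at $p\notin B$ if $L\in\cD_p$. It is \emph{regular} at
$e_i$ if $z^{-\alpha_i}\circ L\circ z^{\alpha_i}\in\cD_{e_i}$, where $z=x-e_i$.
\end{defin}

The regular operators form a sheaf of rings containing $\OO$. Conjugation by
$z^{\alpha_i}$ does not change symbols. So the regular operators of order at most $j$ form
a vector bundle, and the symbol maps it onto $S^jT$.

Let $L\in I$ be regular at $p$. If $p\neq\infty$, the properties of primitives in Section
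\ref{se2.1} show that $\langle L,\omega_k\rangle$ has no pole at $p$. If $p=\infty$, it
vanishes there to order at least $A$. In other words:
\begin{equation}\label{eneg}
\mathrm{ev}\ \text{ maps the sheaf of regular operators in $I$ into }\ \OO(-A)^{\oplus m}\,.
\end{equation}

Let $\cS_j\subset S^jT$ be the subbundle with generic fiber $\sigma_j(I)$. By
\eqref{esymI} it is $T_{\PP^1}\otimes S^{j-1}T$ for $j<n$, and $S^jT$ for $j\geq n$. In
both cases it is globally generated. Put $\tau_i=\tau+e_i'\xi$.

\begin{lemma}\label{lem-sym}
The symbols of order $j$ of the regular operators in $I_j$ form a subsheaf of $\cS_j$
which contains $\cS_j(-B)$. If $j\geq n$, its stalk at $e_i$ also contains
$\tau_i^n\cdot(S^{j-n}T)_{e_i}$.
\end{lemma}

\begin{proof}
At each point the symbols in question form a graded ideal. At $p\notin B$, a local
generator of $T_{\PP^1}$ and the operator $P(\partial_t)$ are regular elements of $I$.
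Their symbols generate $\cS_j$ in degree $j$. At $e_i$ use $z\partial_x$ and
$P(\partial_t+e_i'\partial_x)$. The first is regular because its conjugate is
$z\partial_x+\alpha_i$. The second is regular because $\partial_t+e_i'\partial_x$ kills
$z$. Their symbols are $z\xi$ and $\tau_i^n$, and the ideal they generate contains
$z\cS_j$.
\end{proof}

\subsection{The degree inequality}\label{se3.3}

Let $E\subset I$ be a left $K$--subspace. Define
$$G_j(E)=\sigma_j(E)/\sigma_j(E\cap J)\,,\qquad h_j(E)=\dim_K G_j(E)\,.$$
Then $\sum_jh_j(E)=\dim_K\mathrm{ev}(E)\leq m$. Let $\cG_j(E)$ be the sheaf of classes in
$G_j(E)$ of symbols of regular operators in $E_j$. It is a vector bundle of rank $h_j(E)$.
Put
$$c_j(E)\,:=\,\deg\cG_j(E)+A\,h_j(E)\,.$$

\begin{prop}\label{prop-deg}
We have $\sum_j c_j(E)\leq 0$.
\end{prop}

\begin{proof}
Let $\cQ_j\subset\OO(-A)^{\oplus m}$ be the image of the sheaf of regular operators in
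$E_j$; see \eqref{eneg}. The generic fiber of $\cQ_j/\cQ_{j-1}$ is
$$E_j/(E_{j-1}+E_j\cap J)\,=\,G_j(E)\,,$$
and the quotient of $\cQ_j/\cQ_{j-1}$ by its torsion is $\cG_j(E)$. Hence
$\deg\cQ_j-\deg\cQ_{j-1}\geq\deg\cG_j(E)$. Choose $s$ with $h_j(E)=0$ for $j>s$. A subsheaf
of rank $r$ of $\OO(-A)^{\oplus m}$ has degree at most $-Ar$. So
$$\sum_j\deg\cG_j(E)\,\leq\,\deg\cQ_s\,\leq\,-A\sum_jh_j(E)\,.\qedhere$$
\end{proof}

\section{Vector fields tangent to the branch curves}\label{se4}

In this section $D=\partial_t+v\partial_x$ with $v\in K$. Let $\delta(D)$ be the degree of
the polar divisor of the vector field $v\partial_x$. Thus $D$ spans a subbundle
$\OO(-\delta(D))\subset T$. We say that $D$ is \emph{tangent at} $e_i$ if $v$ has no pole
at $e_i$ and $v(e_i)=e_i'$. Equivalently, the fiber of this subbundle at $e_i$ is spanned
by $\tau_i$. In that case $D(x-e_i)$ vanishes at $e_i$, so $D$ is a regular operator
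there. Let $\nu(D)$ be the number of points $e_i$ at which $D$ is tangent, and put
$$\eps(D)\,:=\,\nu(D)-N/2\,.$$
Our aim is to bound $\eps(D)$ in terms of $\delta(D)$.

\subsection{Two non-vanishing statements}\label{se4.1}

Let $z=0$ be a local equation of a branch curve, or of a polar curve of $D$ which dominates
$U$, near a general point of that curve. In the coordinates $(z,t)$ we have
$D=\partial_t+(Dz)\partial_z$. Suppose that $Dz$ has order $-o\leq 0$ along $z=0$. This is
the case at a pole of $D$ of order $o$, and at a branch curve where $D$ is not tangent. If
$f$ is $z^\beta$ times a unit, then
\begin{equation}\label{eord}
Df\ \text{ has order at least }\beta-o-1\,,\ \text{ with equality if }\beta\neq 0\,.
\end{equation}

\begin{lemma}\label{lem-all}
If $\nu(D)=N$, then $\delta(D)\geq N/(4n)$.
\end{lemma}

\begin{proof}
Suppose not. Then $2n\delta(D)<A$. Let $\omega$ be one of the $\omega_k$, with primitive
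$F$. The operator $P(D)$ is regular away from the poles of $D$, and these are disjoint from
$B$. At a pole of $D$ of order $o\geq1$, the function $P(D)F$ has a pole of order at most
$n(o+1)\leq 2no$, by \eqref{eord}. So $\langle P(D),\omega\rangle$ is a section of a line
bundle of degree $2n\delta(D)-A<0$. Hence $P(D)F=0$.

If $DF$ had a pole along a polar curve of $D$ dominating $U$, then by \eqref{eord} the pole
orders of $F,DF,\dots,D^nF$ would increase strictly. This contradicts $P(D)F=0$. So, for
general $t$, the function $DF$ is holomorphic off the branch points. Near $e_j$ the
function $DF_j$ is $y$ times a holomorphic function, because $D$ is tangent there. It
follows that $\partial_x(DF)\,dx$ is a twisted form on the fiber over $t$.

Along a path $\gamma$ from $e_i$ to $e_j$ we have $F_i=\pi_\gamma+F_j$, and hence
$DF_i=\pi'_\gamma+DF_j$. So this twisted form has periods $\pi'_\gamma$. Thus every
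$\omega_k$ is stationary, contrary to (H3).
\end{proof}

The second statement is an elementary relative of Manin's theorem of the kernel \cite{Ma}.

\begin{lemma}\label{lem-ind}
If $\nu(D)<N$, then the operators $D^bP(D)$, $0\leq b<m$, are linearly independent over $K$
modulo $J$.
\end{lemma}

\begin{proof}
Choose $e_i$ where $D$ is not tangent, and let $F^{(k)}$ be the primitive of $\omega_k$
given by short paths from $e_i$. Write $P(D)F^{(k)}=yr_k$ with $r_k\in K$. The determinant
of the matrix $(\langle D^bP(D),\omega_k\rangle)$ is $y^{-m}$ times the Wronskian of the
$yr_k$ with respect to $D$. So it equals the Wronskian of the $r_k$.

Suppose that it vanishes. Then the $r_k$ are dependent over the constants of the
differential field $(K,D)$. So $\sum\lambda_kr_k=0$ for some $\lambda_k\in K$, not all
zero, with $D\lambda_k=0$. The function $\Phi=\sum\lambda_kF^{(k)}$ satisfies $P(D)\Phi=0$.
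If $\Phi\neq0$, its order along $x=e_i$ lies in $\alpha_i+\mathbb Z$. By \eqref{eord} the
orders of $\Phi,D\Phi,\dots,D^n\Phi$ then decrease strictly, which is impossible. Hence
$\Phi=0$.

Continue this identity along a path $\gamma$ from $e_i$ to $e_j$. Near $x=e_j$ it says that
$\sum\lambda_k\int_\gamma\omega_k$, which is an element of $K$, equals $y$ times a
meromorphic function. Since $\alpha_j\notin\mathbb Z$, it is zero. Now evaluate the
$\lambda_k$ at a general point $(x_0,t_0)$. By Lemma \ref{lem-zero} the form
$\sum\lambda_k(x_0,t_0)\,\omega_k$ vanishes on the fiber over $t_0$. This contradicts (H1).
\end{proof}

\subsection{Operators of bounded transversal order}\label{se4.2}

\begin{prop}\label{prop-strip}
If $\nu(D)<N$, then for every integer $1\leq\ell\leq m$,
$$\ell\,\bigl(\eps(D)-(\ell-1)\delta(D)\bigr)\,\leq\,2n^2N\,.$$
\end{prop}

\begin{proof}
Write $\delta,\nu,\eps$ for the invariants of $D$, and put $\rho=\eps-(\ell-1)\delta$. We
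may assume that $\rho>0$. Let
$$V\,=\,\sum_{b\geq0}\cD_nD^b\,=\,\bigoplus_{a\leq n,\ b\geq 0}K\,\partial_x^aD^b\,,$$
where $\cD_n$ is the space of all operators of order at most $n$. Since
$[D,\cD_n]\subset\cD_n$, the space $V$ is stable under left multiplication by $D$. For
$j\geq n$, the space $\sigma_j(V)$ is the generic fiber of the subbundle
$$\mathcal V_j\,:=\,\OO(-\delta)^{\otimes(j-n)}\otimes S^nT\,\subset\,S^jT\,.$$

We apply Proposition \ref{prop-deg} to $E=(I\cap V)_s$, where $s=n+\ell-1$, and drop $E$
from the notation. The operators $D^bP(D)$, $b<\ell$, lie in $E$. So Lemma \ref{lem-ind}
gives
\begin{equation}\label{esum}
\sum_jh_j\,\geq\,\ell\,.
\end{equation}
Next we find symbols of regular operators in $E$, in three ranges.

For $j<n$ we have $E_j=I_j$. By Lemma \ref{lem-sym} we get all of $\cS_j(-B)$.

Let $n\leq j\leq s$. At any point there is a regular operator $fD+f_0$, with $f,f_0\in K$,
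whose symbol generates $\OO(-\delta)$. Left multiplication by it preserves both $I$ and
$V$. Applying it $j-n$ times to the regular operators in $I_n$, we get all of
$\mathcal V_j(-B)$.

Let $2n\leq j\leq s$, and let $D$ be tangent at $e_i$. If $R\in\cD_n$ is regular at $e_i$,
then $RD^{j-2n}P(D)$ lies in $E_j$ and is regular at $e_i$. These operators give the whole
stalk of $\mathcal V_j$ at $e_i$. So in this range we get all of $\mathcal V_j(-B')$, where
$B'$ consists of the $N-\nu$ points at which $D$ is not tangent.

The bundles $\cS_j$ and $S^nT$ are globally generated, so their images have non-negative
degree. Using $A\geq N/2$, $j-n\leq\ell-1$ and $\eps\leq N/2$, we obtain
\begin{align*}
c_j&\,\geq\,h_j\bigl(A-(N-\nu)-(\ell-1)\delta\bigr)\,\geq\,h_j\,\rho
&&\text{for }j\geq 2n\,,\\
c_j&\,\geq\,h_j\bigl(A-N-(\ell-1)\delta\bigr)\,\geq\,h_j(\rho-N)&&\text{for }j<2n\,.
\end{align*}
Moreover $h_j\leq j$ for $j<n$, and $h_j\leq n+1$ for all $j$. Hence
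$\sum_{j<2n}h_j\leq n(3n+1)/2\leq 2n^2$. Proposition \ref{prop-deg} now gives
$\rho\sum_jh_j\leq 2n^2N$, and we conclude by \eqref{esum}.
\end{proof}

We shall use the results of this section in the following form. For $j\geq 2$ put
\begin{equation}\label{ebeta}
\beta_j\,:=\,\sup_D\,\max\Bigl\{0,\ \eps(D)-\tfrac j2\bigl(\delta(D)+1\bigr)\Bigr\}\,.
\end{equation}

\begin{cor}\label{cor-beta}
Let $\Sigma$ be a set of at most $m$ integers, each at least $4n$. Then
$\sum_{j\in\Sigma}\beta_j\leq 16n^2N$.
\end{cor}

\begin{proof}
Two distinct vector fields $D,D'$ are both tangent at no fewer than $\eps(D)+\eps(D')$
points. At these points the nonzero vertical vector field $D-D'$ vanishes, and it has at
most $\delta(D)+\delta(D')+2$ zeros. So at most one $D$ satisfies $\eps(D)>\delta(D)+1$.
Only this $D$ can give a positive value in \eqref{ebeta}. Assume that it exists, and write
$\eps,\delta$ for its invariants.

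If $\nu(D)=N$, then Lemma \ref{lem-all} gives $j\delta/2\geq N/2=\eps$ for $j\geq4n$. So
the sum is zero.

If $\nu(D)<N$, put $\ell=\min\{m,\lceil\eps/(2\delta+2)\rceil\}$. Then
$(\ell-1)\delta\leq\eps/2$, and Proposition \ref{prop-strip} gives $\ell\eps\leq4n^2N$. The
number of $j\in\Sigma$ with $\beta_j>0$ is at most $\min\{m,2\eps/(\delta+1)\}\leq4\ell$,
and each $\beta_j$ is at most $\eps$.
\end{proof}

\section{The main estimate}\label{se5}

\begin{teo}\label{main}
Under the assumptions {\rm (H1)--(H3)} we have $m^2\leq 1044\,n^4N$.
\end{teo}

For the proof we take $E=I$ in Section \ref{se3.3}, and write $h_j,\cG_j,c_j$ for its
invariants. By \eqref{edim} and \eqref{esymI}, we have $\sum h_j=m$ and $h_0=0$. The spaces
$\mathfrak a_j=\sigma_j(J)$ form a graded ideal of $K[\xi,\tau]$, and
$h_j=\dim S^j/\mathfrak a_j$ for $j\geq n$.

\subsection{A first bound}\label{se5.1}

\begin{lemma}\label{lem-crude}
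For all $j$ we have $c_j\geq -nN/2$. If $h_j\geq3n$, then $c_j\geq Nh_j/6$.
\end{lemma}

\begin{proof}
Let $\overline\cG_j$ be the image of $\cS_j$ in $G_j(I)$. It is globally generated, so its
degree is non-negative. By Lemma \ref{lem-sym}, the quotient $\overline\cG_j/\cG_j$ is a
sum of $\Bbbk$--vector spaces supported at the $e_i$. Each has dimension at most $h_j$.
Each also has dimension at most $n$: for $j<n$ the rank of $\cS_j$ is $j$, and for $j\geq n$
it is spanned by the monomials $\xi^{j-b}\tau_i^b$ with $b<n$. So
$c_j\geq N(h_j/2-\min\{h_j,n\})$, which gives both statements.
\end{proof}

The next lemma is classical. We include the proof.

\begin{lemma}\label{lem-bin}
Let $j\geq n$ and $\mathfrak a_j\neq0$. Then $h_{j+1}\leq h_j$. If equality holds, then
$\mathfrak a_j=p\,S^{j-h_j}$ for a form $p$ of degree $h_j$.
\end{lemma}

\begin{proof}
Let $p$ be the greatest common divisor of $\mathfrak a_j$. Write
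$\mathfrak a_j=p\,\mathfrak b$, where $\mathfrak b\subset S^{j'}$ has dimension $r$. On the
projective line over $K$ with coordinates $\xi,\tau$, the kernel of the surjection
$\mathfrak b\otimes\OO\to\OO(j')$ is a sum of $r-1$ line bundles $\OO(-a_k)$, with
$a_k\geq1$ and $\sum a_k=j'$. Hence
$$\dim\mathfrak a_{j+1}\,\geq\,\dim S^1\mathfrak b\,=\,2r-\#\{k\mid a_k=1\}\,\geq\,r+1\,.$$
This means that $h_{j+1}\leq h_j$. If equality holds then all $a_k=1$. So $j'=r-1$ and
$\mathfrak b=S^{j'}$.
\end{proof}

\subsection{Steady orders}\label{se5.2}

Call $j$ \emph{steady} if
$$j\geq36n^2\qquad\text{and}\qquad 0<h_{j+1}=h_j<3n\,.$$

\begin{prop}\label{prop-steady}
If $j$ is steady, then $c_j\geq h_j\min\{j,N/2\}-3n\beta_j$.
\end{prop}

\begin{proof}
Put $\kappa=h_j$. Since $\kappa<j+1$ we have $\mathfrak a_j\neq0$. By Lemma \ref{lem-bin},
$\mathfrak a_j=p\,S^{j-\kappa}$ with $\deg p=\kappa$.

\smallskip
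\emph{Step 1: degrees of forms.} A nonzero form $q\in S^k$ spans a line subbundle of
$S^kT$. Write this subbundle as $\OO(k-d(q))$. Its fiber at $e_i$ is spanned by a nonzero
binary form $q|_{e_i}$ with coefficients in $\Bbbk$. A product of nonzero binary forms is
nonzero, so $d(qq')=d(q)+d(q')$. We have $d(\xi)=-1$. If $\xi$ does not divide $q$, then the
coefficient of $\tau^k$ is a nonzero map $\OO(k-d(q))\to\OO$, and so $d(q)\geq k$. If $q$
is the symbol of $D=\partial_t+v\partial_x$, then $d(q)=\delta(D)+1$.

Finally, $q$ gives a map $\OO(-d(q))\to S^k(T(-1))$, and $T(-1)$ has trivial determinant.
So the discriminant of $q$ is a section of $\OO((2k-2)d(q))$. If $q$ is squarefree, it
follows that $q|_{e_i}$ has a multiple factor for at most $(2k-2)d(q)$ indices $i$.

\smallskip
\emph{Step 2: the degree of $\cG_j$.} The sheaf $\overline\cG_j$ is the quotient of $S^jT$
by the subbundle $\OO(\kappa-d(p))\otimes S^{j-\kappa}T$. Its degree is
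$$j(j+1)-(j-\kappa+1)\bigl(j-d(p)\bigr)\,=\,\kappa j+(j-\kappa+1)\,d(p)\,.$$
Let $\mu_i$ be the multiplicity of $\tau_i$ as a factor of $p|_{e_i}$. By Lemma
\ref{lem-sym}, the stalk of $\overline\cG_j/\cG_j$ at $e_i$ is a quotient of the part of
degree $j$ of $\Bbbk[\xi,\tau]/(p|_{e_i},\tau_i^n)$. Since $j\geq n+\kappa$, the ideal
$(p|_{e_i},\tau_i^n)$ contains in degree $j$ all multiples of the greatest common divisor
$\tau_i^{\min\{\mu_i,n\}}$. So the stalk has dimension at most $\mu_i$. Therefore
\begin{equation}\label{ecj}
c_j\,\geq\,\kappa j+(j-\kappa+1)\,d(p)+\frac{\kappa N}2-\sum_i\mu_i\,.
\end{equation}

\smallskip
\emph{Step 3: the multiplicities.} Up to a scalar, write $p=\xi^b\prod_aq_a^{r_a}$, where
the $q_a$ are distinct irreducible forms over $K$ other than $\xi$. Put
$$\kappa'=\kappa-b\,,\qquad d'=\sum_ar_a\,d(q_a)=d(p)+b\,\geq\,0\,.$$
Apply Step 1 to the squarefree form $\prod q_a$. Apart from at most $2\kappa d'$ exceptional
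indices $i$, the form $\tau_i$ divides at most one $q_a|_{e_i}$, and it does so with
multiplicity one. For the non-exceptional indices, $\mu_i$ is thus $0$ or one of the $r_a$.
For the exceptional ones, $\mu_i\leq\kappa'$.

If $r_a\leq\kappa'/2$ for all $a$, we get $\sum\mu_i\leq\kappa'N/2+2\kappa^2d'$.

Otherwise there is one factor $q_a$ with $r:=r_a>\kappa'/2$. It has degree one, so we may
take it to be the symbol of a vector field $D=\partial_t+v\partial_x$. Note that
$d'\geq r(\delta(D)+1)$. For a non-exceptional $i$ we have $\mu_i=r$ if $D$ is tangent at
$e_i$, and $\mu_i\leq\kappa'-r$ if it is not. Hence
\begin{align*}
\sum_i\mu_i&\,\leq\,r\,\nu(D)+(\kappa'-r)(N-\nu(D))+2\kappa^2d'\\
&\,=\,\frac{\kappa'N}2+(2r-\kappa')\,\eps(D)+2\kappa^2d'\,.
\end{align*}
Here $0<2r-\kappa'\leq r<3n$. So \eqref{ebeta} gives
$$(2r-\kappa')\,\eps(D)\,\leq\,r\Bigl(\beta_j+\tfrac j2(\delta(D)+1)\Bigr)
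\,\leq\,3n\beta_j+\frac{jd'}2\,.$$
Thus in both cases
\begin{equation}\label{emu}
\sum_i\mu_i\,\leq\,\frac{\kappa'N}2+3n\beta_j+\Bigl(\frac j2+2\kappa^2\Bigr)d'\,.
\end{equation}

\smallskip
\emph{Step 4.} Insert \eqref{emu} and $d(p)=d'-b$ into \eqref{ecj}. This gives
$$c_j\,\geq\,\kappa'j+\frac{bN}2+b(\kappa-1)
+\Bigl(\frac j2-\kappa+1-2\kappa^2\Bigr)d'-3n\beta_j\,.$$
Since $\kappa\leq3n-1$ and $j\geq36n^2$, the coefficient of $d'$ is non-negative. As
$\kappa'+b=h_j$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{se5.3}

Put $w_j=N/6$ if $h_j\geq3n$, and $w_j=\min\{j,N/6\}$ otherwise. We compare $c_j$ with
$h_jw_j$ for the indices with $h_j>0$. There are at most $m$ of them, and they are of three
kinds.
\begin{enumerate}
\item If $h_j\geq3n$, then $c_j\geq h_jw_j$ by Lemma \ref{lem-crude}.

\item If $j$ is steady, then $c_j\geq h_jw_j-3n\beta_j$ by Proposition \ref{prop-steady}.
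By Corollary \ref{cor-beta} the terms $3n\beta_j$ add up to at most $48n^3N$.

\item For the remaining indices $h_j<3n$, so $h_jw_j\leq nN/2$. Lemma \ref{lem-crude} gives
$c_j\geq h_jw_j-nN$. At most $36n^2$ of these indices are smaller than $36n^2$. By Lemma
\ref{lem-bin}, once $j\geq36n^2$ and $h_j<3n$ the sequence $h_j$ is non-increasing, and it
drops at every index of the present kind. So there are at most $36n^2+3n\leq39n^2$ such
indices.
\end{enumerate}
Proposition \ref{prop-deg} now gives
$$\sum_jh_jw_j\,\leq\,48n^3N+39n^3N\,=\,87n^3N\,.$$

On the other hand, the indices with $1\leq j\leq m/(6n)$ and $h_j<3n$ contribute at most
$m/2$ to $\sum h_j=m$. For all other $j\geq 1$ we have $w_j\geq m/(6n)$, because
$m\leq N-A-1\leq N$. Hence $\sum h_jw_j\geq m^2/(12n)$, and $m^2\leq1044\,n^4N$. \qed

\section{Totally geodesic subvarieties and isogeny factors}\label{se6}

\subsection{Hyperelliptic curves}\label{se6.1}

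\begin{teo}\label{thm-hyp}
Let $C_t$, $t\in U$, be a non-isotrivial holomorphic family of hyperelliptic curves of
genus $g\geq2$. Assume that one of the following holds:
\begin{enumerate}
\item the period map takes values in a complete totally geodesic complex submanifold of
dimension $d$ of the Siegel space;
\item the normalized period matrices lie in an affine subspace of dimension $d$ of the
space of symmetric matrices.
\end{enumerate}
Then $d\geq g^{1/4}/8-1$.
\end{teo}

\begin{proof}
After shrinking $U$ we are in the situation \eqref{ehyp}, and the configuration of branch
points is not rigid. There is a frame $\omega_1,\dots,\omega_g$ of holomorphic forms whose
periods lie in a space of dimension $n\leq d+1$. In case (1) this is Lemma \ref{lem-tg},
together with Section \ref{se2.2}. In case (2) take the normalized differentials. By Lemma
\ref{lem-tor} one of the $\omega_k$ is not stationary. Theorem \ref{main} gives
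$$g^2\,\leq\,1044\,(d+1)^4(2g+2)\,\leq\,3132\,(d+1)^4g\,,$$
and $3132<8^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The constructible set $Y\cap\hg$ contains a curve. So there is a non-isotrivial family of
hyperelliptic curves over a disc with Jacobians in $Y$. The preimage of $Y$ in the Siegel
space is a countable union of complete totally geodesic complex submanifolds of dimension
$\dim Y$. The period map of the disc takes values in one of them, and Theorem
\ref{thm-hyp}(1) applies.
\end{proof}

\begin{cor}\label{cor}\mbox{}
\begin{enumerate}
\item For a non-isotrivial family of hyperelliptic curves of genus $g$ over a smooth
connected variety, the Zariski closure of the monodromy group in ${\rm Sp}_{2g}$ has
dimension at least $g^{1/4}/4-2$.
\item A special subvariety of $\ag$ of dimension less than $g^{1/4}/8-1$ contains only
finitely many hyperelliptic Jacobians, and the corresponding curves are defined over $\Qb$.
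\end{enumerate}
\end{cor}

\begin{proof}
Let $M$ be the identity component of the Zariski closure. The lift of the period map to the
universal cover takes values in an orbit of $M(\mathbb R)^+$, and this orbit is a complete
totally geodesic complex submanifold of the Siegel space \cite[Sections 3 and 4]{Mo1}. Its
real dimension is at most $\dim M$. So (1) follows from Theorem \ref{thm-hyp}. Part (2)
follows from Theorem \ref{th1} and the Torelli theorem, because $\hg$ and all special
subvarieties are defined over $\Qb$.
\end{proof}

\begin{remark}\label{rem-ex}
The curves $y^2=x^{2g+2}+tx^{g+1}+1$ form a non-isotrivial family. They have the
automorphism $x\mapsto\zeta x$, where $\zeta$ is a primitive $(g+1)$-th root of unity. It
acts on the holomorphic $1$--forms with eigenvalues $\zeta,\dots,\zeta^g$. So its fixed
locus in the Siegel space has dimension equal to the number of pairs $1\leq a\leq b\leq g$
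with $a+b=g+1$. The family therefore lies on a special subvariety of dimension
$\lfloor(g+1)/2\rfloor$. We do not know whether Theorem \ref{th1} holds with a bound linear
in $g$.
\end{remark}

\subsection{Abelian covers}\label{se6.2}

As in the proof of Theorem \ref{th1}, Theorem \ref{th2} reduces to a statement on a disc.

\begin{teo}\label{thm-ab}
Let $C_t\to\PP^1$, $t\in U$, be a non-isotrivial family of connected abelian covers with
$N$ branch points. If the period map takes values in a complete totally geodesic complex
submanifold of dimension $d$, then $d\geq N^{1/4}/36-1$.
\end{teo}

\begin{proof}
We may assume that $N\geq40$. The configuration of all the branch points is not rigid. For
a character $\chi$ of the Galois group, let $\alpha_i(\chi)\in\mathbb R/\mathbb Z$ be as in
Section \ref{se2.2}. Let $R(\chi)$ be the set of branch points with $\alpha_i(\chi)\neq0$.
Denote by $\|\alpha\|$ the distance from $\alpha$ to $\mathbb Z$. We first find a character
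such that
\begin{equation}\label{echi}
R(\chi)\ \text{ is not rigid, and }\ \sum_i\|\alpha_i(\chi)\|\,\geq\,N/20\,.
\end{equation}

We have $1-\cos2\pi\alpha\leq2\pi\|\alpha\|$. So the mean of $\|\alpha\|$ over a coset of a
nontrivial finite subgroup of $\mathbb R/\mathbb Z$ is at least $1/(2\pi)$. Averaging over
all characters, we find $\chi_0$ with $\sum\|\alpha_i(\chi_0)\|\geq N/(2\pi)$. If
$R(\chi_0)$ is not rigid, take $\chi=\chi_0$.

Suppose that $R(\chi_0)$ is rigid. It has at least $N/\pi$ points. After a M\"obius
transformation depending on $t$ these points are constant, and then some other branch point
$e_k$ is not constant. Choose $\chi_1$ with $\alpha_k(\chi_1)\neq0$. Averaging over the
characters $\chi_1\chi_0^b$, we find one of them, $\chi$, for which the sum of
$\|\alpha_i(\chi)\|$ over the points of $R(\chi_0)$ is at least $N/(2\pi^2)>N/20$. The set
$R(\chi)$ contains $e_k$ and at least three points of $R(\chi_0)$. So \eqref{echi} holds.

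Replacing $\chi$ by $\overline\chi$ if necessary, we are in the setting of Section
\ref{se2.1}, with $N'\leq N$ branch points. By \eqref{echi} we have $N'-A\geq N/20\geq2$.
So the space of twisted forms has dimension $m=N'-A-1\geq N/40$. The maps $Z(t)$ commute
with the Galois group. Hence Lemma \ref{lem-tg} provides a frame of twisted forms with
periods in a space of dimension at most $d+1$. By Lemma \ref{lem-tor} it satisfies (H3).
Theorem \ref{main} gives $(N/40)^2\leq1044\,(d+1)^4N$, and $1600\cdot1044<36^4$.
\end{proof}

\subsection{Multiplicities}\label{se6.3}

\begin{teo}\label{thm-mult}
Let $X_t$, $t\in U$, be a family of polarized abelian varieties of dimension $a$ with
non-constant period map. Let $C_t$ be a family of hyperelliptic curves of genus $g$, with a
family of surjective homomorphisms $J(C_t)\to X_t^m$. Then $m\leq130\,a^2\sqrt{2g+2}$.
\end{teo}

\begin{proof}
Choose a holomorphic family of $1$--forms $\theta(t)$ on $X_t$ whose Gauss--Manin
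derivative does not lie in $H^{1,0}(X_t)$ for general $t$. Let $\omega_1,\dots,\omega_m$ be
its pullbacks to $C_t$ by the $m$ components of the homomorphism. They are linearly
independent for general $t$. Their periods lie in the span of the $2a$ periods of $\theta$.
They are not stationary, because each pullback is an injective morphism of variations of
Hodge structure. Theorem \ref{main} gives $m^2\leq1044\,(2a)^4(2g+2)$, and
$16\cdot1044<130^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Choose a polarization of $X$ and a surjection $J(C)\to X^m$. Spread these data out over a
smooth connected variety over $\Qb$. Since $X$ cannot be defined over $\Qb$, the resulting
family of polarized abelian varieties has non-constant moduli. Apply Theorem
\ref{thm-mult} to a disc in the base along which the moduli vary.
\end{proof}

\begin{remark}\label{rem-lim}
The restriction to abelian covers enters through \eqref{eneg}. The primitives take values
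in a local system of rank one, so every order $j$ gains at least $h_jN/2$ in Proposition
\ref{prop-deg}. For a general cover of the line, the local monodromies are reflections in a
local system of higher rank. A symbol then gains only at those branch points where it
involves the reflected direction, and the estimates of Sections \ref{se4} and \ref{se5} no
longer lead to a contradiction. Whether Theorem \ref{th1} holds for the whole Jacobian
locus, with some bound tending to infinity, is left open.
\end{remark}

\end{document}
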